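\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[plainpages,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tz}{\tilde{z}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\im}{Im}
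\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Hyperbolic quasi-K\"ahler groups]%
{Quasi-K\"ahler groups, hyperbolic groups, and monodromy at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which new hyperbolic groups appear as fundamental groups when a
divisor is removed from a projective manifold. A word hyperbolic group is
quasi-projective if and only if it is projective or, modulo a finite normal
subgroup, a free product of cyclic groups. The same holds for groups
hyperbolic relative to proper $\CAT(0)$ subgroups, and there is a version for
quasi-K\"ahler groups. More generally, a non-elementary acylindrical or
$\CAT(-1)$ action of a quasi-K\"ahler group comes from a pencil as soon as one
local monodromy is loxodromic. The main tool is a weak Lefschetz theorem: a
connected boundary divisor which is not negative definite either is a fiber of
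a pencil, or has a punctured neighborhood carrying a subgroup of finite index.
No residual finiteness is assumed.
\end{abstract}
\maketitle

\section{Introduction}
\label{sect:intro}

\subsection{Quasi-K\"ahler groups and $3$-manifold groups}

Let $X$ be a compact, connected K\"ahler manifold, let $D$ be a divisor with
simple normal crossings, and put $U=X\setminus D$. Groups of the form
$G=\pi_1(U)$ are called \emph{quasi-K\"ahler}, or \emph{quasi-projective} when
$X$ is projective. When $D$ is empty, they are called K\"ahler and projective,
respectively. Serre's problem asks for a description of these classes.

Fundamental groups of $3$-manifolds have served as a test case. Dimca and Suciu
\cite{DS} proved that a K\"ahler group which is the group of a closed,
orientable $3$-manifold is finite. Dimca, Papadima and Suciu \cite{DPS} raised
the quasi-K\"ahler question, and answered it for $1$-formal groups, up to
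Malcev completion. Friedl and Suciu \cite{FS} then excluded hyperbolic pieces
in the quasi-projective case, and Biswas and Mj \cite{BM} completed that
classification.

The last two papers rest on the work of Agol and Wise, which provides finite
covers with large first Betti number. For general hyperbolic groups there is no
such supply. Many have Kazhdan's property, and a recent preprint \cite{OA}
constructs one that is not residually finite. On the other hand, harmonic maps
impose strong restrictions on hyperbolic \emph{K\"ahler} groups; see
\cite{ABCKT, CT, DG}. So one would like to know which hyperbolic groups are
quasi-K\"ahler without being K\"ahler. Free groups are examples. We show that
there are essentially no others.

\subsection{Hyperbolic groups}

Let $\FF$ be the class of groups having a finite normal subgroup whose quotient
is a free product of finitely many cyclic groups. These groups are virtually
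free, and every virtually cyclic group is among them. By a $\CAT(0)$ group we
mean one that acts properly and cocompactly on a proper $\CAT(0)$ space.

\begin{theorem}
\label{thm:hyp}
Let $G$ be a word hyperbolic group or, more generally, a group which is
hyperbolic relative to finitely many proper $\CAT(0)$ subgroups.
\begin{enumerate}
\item $G$ is quasi-projective if and only if $G$ is projective or $G\in\FF$.
\item If $G$ is quasi-K\"ahler, then $G$ is the fundamental group of a compact
K\"ahler orbifold, or $G\in \FF$.
\item If $G$ is virtually torsion-free, then $G$ is quasi-K\"ahler if and only
if $G$ is K\"ahler or $G\in\FF$.
\end{enumerate}
\end{theorem}

In particular, a one-ended hyperbolic quasi-projective group is projective.
We do not classify hyperbolic projective groups. The theorem says that, for
hyperbolic groups, Serre's problem for open varieties is the same as the
problem for projective ones.

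\subsection{Meridians and cusps}

Theorem \ref{thm:hyp} follows from a statement about the boundary of $U$.
Throughout, we assume $n=\dim X\ge 2$; a curve can be replaced by its product
with $\CP^1$. Fix a K\"ahler form $\omega$ on $X$, and let $D_i$ be the
irreducible components of $D$. A \emph{meridian} of $D_i$ is an element of $G$
conjugate to a small positive loop around $D_i$. A union $B$ of components of
$D$ is \emph{negative definite} if the matrix
\[
Q_{ij}=D_i\cdot D_j\cdot[\omega]^{n-2}, \qquad D_i,D_j\subseteq B,
\]
is negative definite.

\begin{theorem}
\label{thm:cusp}
Assume $G=\pi_1(U)$ is hyperbolic relative to finitely many proper subgroups,
and $G\notin\FF$. Let $B$ be a connected component of the union of those $D_i$
whose meridians have infinite order. Then $B$ is negative definite, and its
meridians are parabolic. If the peripheral subgroups are $\CAT(0)$ groups, then
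there is no such $B$; that is, all meridians have finite order.
\end{theorem}

Thus the part of the boundary which does not come from an orbifold structure
behaves like the cusps of a ball quotient.

\subsection{Monodromy at infinity}

The method applies to actions which are far from faithful. A \emph{pencil} is a
holomorphic surjection $f\colon X\to C$, with connected fibers, onto a compact
Riemann surface. We call it \emph{open} if $D$ contains one of its fibers. Let
$K_f\subseteq G$ be the image of $\pi_1(f^{-1}(t)\setminus D)$, for $t$
general. This subgroup is normal, and for an open pencil $G/K_f$ is the group
of a non-compact orbifold curve, hence a free product of cyclic groups.

\begin{theorem}
\label{thm:mono}
Let $G=\pi_1(U)$.
\begin{enumerate}
\item \label{mono1}
Let $\Gamma$ be a group acting acylindrically on a Gromov hyperbolic space, and
let $\rho\colon G\to \Gamma$ be a homomorphism whose image is not virtually
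cyclic. If $\rho$ sends some meridian to a loxodromic element, then $\rho(K_f)$
is finite for some open pencil $f$.
\item \label{mono2}
Let $G$ act by isometries on a complete $\CAT(-1)$ space, preserving no
geodesic line. If some meridian has positive translation length, then there are
an open pencil $f$ and a non-empty, closed, convex, $G$-invariant subspace on
which $K_f$ acts trivially.
\end{enumerate}
\end{theorem}

The model for this result is a theorem of Loray, Pereira and Touzet \cite{LPT}.
Answering a question of Corlette and Simpson \cite{CS}, they proved that a
Zariski dense representation of a quasi-projective group in
$\mathrm{SL}_2(\C)$ which is not quasi-unipotent at infinity factors
projectively through an orbifold curve. Theorem \ref{thm:mono} requires no
linearity. It applies to mapping class groups acting on curve complexes, to
trees of arbitrary valence, and to infinite-dimensional hyperbolic spaces. It
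also yields a topological analogue of the big Picard theorem.

\begin{corollary}
\label{cor:picard}
Let $M$ be a closed manifold of negative curvature. Every continuous map
$U\to M$ is homotopic to a map which either extends over $X$ or factors through
a finite graph.
\end{corollary}

\subsection{A weak Lefschetz theorem}

All these results depend on the following one, in which nothing is assumed
about $G$.

\begin{theorem}
\label{thm:lef}
Let $B$ be a connected union of components of $D$ which is not negative
definite, and let $N\subseteq X$ be a connected open neighborhood of $B$. Then
either the image of $\pi_1(N\setminus D)\to\pi_1(X\setminus D)$ has finite
index, or $B$ is the support of a fiber of a pencil on $X$.
\end{theorem}

For a divisor with ample normal bundle in a projective manifold, finiteness of
the index is Nori's weak Lefschetz theorem \cite{No}; an $L^2$ approach is due
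to Napier and Ramachandran \cite{NR}. The closest earlier work on the
borderline case is that of Dingoyan \cite{Di}. He studies divisors of
self-intersection zero whose fundamental group has infinite index in
$\pi_1(X)$, by $L^2$ methods on coverings of $X$. We need the group
$\pi_1(X\setminus D)$ instead, which may be large when $X$ is simply connected.
Our coverings have infinite ramification along $D$, and do not have bounded
geometry.

The passage from commuting meridians to a pencil follows the plan of
\cite{LPT}. There the pencil is produced by Totaro's theorem \cite{To}, on a
finite cover supplied by the residual finiteness of linear groups. Theorem
\ref{thm:lef} replaces that step.

\subsection{Organization of the paper}

Section \ref{sect:pencils} collects standard facts on meridians and pencils. In
Section \ref{sect:pot} we solve a $dd^c$-equation on an infinite covering of
$U$, and in Section \ref{sect:lef} we use the solution to prove Theorem
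\ref{thm:lef}. Section \ref{sect:length} relates translation lengths of
meridians to intersection numbers. The remaining results are proved in Section
\ref{sect:proofs}. We end with applications and examples in Section
\ref{sect:apps}.

\section{Meridians and pencils}
\label{sect:pencils}

The results of this section are known in substance. We include the proofs, to
have them in the form we need. We will use Serre's theorem that every finite
group acts freely on some simply connected projective manifold; see
\cite[Chapter 1]{ABCKT}.

\subsection{Meridians of finite order}

Part \eqref{f3} of the next lemma is usually attributed to Koll\'ar.

\begin{lemma}
\label{lem:finite}
Suppose all meridians have finite order in $G$.
\begin{enumerate}
\item \label{f1} $G$ is the fundamental group of a compact K\"ahler orbifold.
\item \label{f2} If $G$ is virtually torsion-free, then $G$ is K\"ahler.
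\item \label{f3} If $X$ is projective, then $G$ is projective.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{f1} Let $m$ be a common multiple of the orders of the meridians. Then
$G$ is the fundamental group of the orbifold $\mathcal X$ obtained by giving
each $D_i$ multiplicity $m$.

\eqref{f2} Choose a torsion-free normal subgroup $G'$ of finite index, and set
$A=G/G'$. The corresponding cover $U'\to U$ extends to a finite normal cover of
$X$. Let $X'$ be an $A$-equivariant projective resolution of the latter,
isomorphic to it over $U'$. Then $X'$ is a compact K\"ahler manifold.

A small loop around a component of $X'\setminus U'$ projects into the
complement of $D$ in a polydisc. The fundamental group of this complement is
abelian and generated by meridians, so it has finite image in $G$. The loop is
therefore trivial in $G'$, and $\pi_1(X')=G'$. If $A$ acts freely on a simply
connected projective manifold $W$, then $(X'\times W)/A$ has fundamental group
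$G$.

\eqref{f3} On $\mathcal X$ there are orbifold line bundles $L_i$ with
$L_i^m=\OO(D_i)$. The projective bundle $\mathcal P$ of
$(\OO\oplus\bigoplus_i L_i)^{\oplus 3}$ has orbifold fundamental group $G$. Its
underlying space is projective, because taking $m$-th powers of the coordinates
defines a finite map to a projective bundle over $X$.

A non-trivial isotropy element of $\mathcal X$ has at least two eigenspaces in
the fiber of the vector bundle, each of dimension at least $3$. So the points
of $\mathcal P$ with non-trivial isotropy form a subset of codimension at least
$3$. Its complement is smooth, with fundamental group $G$. A general
$2$-dimensional linear section misses this subset. It is a smooth projective
surface, and its group is $G$ by the Lefschetz theorem for quasi-projective
varieties \cite[Part II, \S1.2]{GM}.
\end{proof}

\subsection{Open pencils}

\begin{lemma}
\label{lem:pencil}
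Let $f\colon X\to C$ be a pencil, with $f^{-1}(b)\subseteq D$. Then $K_f$ is
normal in $G$, and $G/K_f$ is a free product of finitely many cyclic groups. If
$N$ is a connected neighborhood of $f^{-1}(b)$, then $K_f$ lies in the image of
$\pi_1(N\setminus D)$.
\end{lemma}

\begin{proof}
There is a finite set $S\ni b$ such that $U'=U\setminus f^{-1}(S)$ is a locally
trivial fibration over $C\setminus S$. The group of the fiber has normal image
in $\pi_1(U')$, with quotient $\pi_1(C\setminus S)$. This quotient is free on
the handle generators and the loops $\delta_c$ around the points
$c\in S\setminus\{b\}$.

To pass from $\pi_1(U')$ to $G$, we kill small loops around the components of
$f^{-1}(S)$ not contained in $D$. Each of them maps to a conjugate of a power
of some $\delta_c$, with $c\ne b$. This gives the first two assertions. The
last holds because the fibers near $f^{-1}(b)$ lie in $N$.
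\end{proof}

\begin{lemma}
\label{lem:F}
Every group in $\FF$ is quasi-projective.
\end{lemma}

\begin{proof}
A free product of finitely many cyclic groups is the group of an orbifold $O$
obtained from $\C$ by introducing punctures and cone points. So $G\in\FF$ acts
properly on the universal cover $\widetilde O$. Take a free normal subgroup
$G'\subseteq G$ of finite index, and let $A=G/G'$ act freely on a simply
connected projective manifold $W$. Then $\widetilde O/G'$ is an algebraic
curve, and $(\widetilde O\times W)/G=((\widetilde O/G')\times W)/A$ is a smooth
quasi-projective variety with fundamental group $G$.
\end{proof}

\subsection{Extending a local fibration}

The following is a special case of a theorem of Totaro \cite{To} and Pereira
\cite{Pe}. The argument is Pereira's. We use the normalization
$d^c=\frac{i}{4\pi}(\bar\partial-\partial)$.

\begin{lemma}
\label{lem:extend}
Let $W\subseteq X$ be an open set which admits a proper holomorphic submersion
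onto a disc, with connected fibers $L_s$. Then some $L_s$ is a fiber of a
pencil on $X$.
\end{lemma}

\begin{proof}
Pick distinct points $s_0,s_1,s_2$ of the disc. The $L_s$ are homologous, so
the $dd^c$-lemma gives functions $g_1,g_2$ with
$dd^cg_j=[L_{s_0}]-[L_{s_j}]$. These functions are pluriharmonic away from
their poles, hence constant on all the other $L_s$. Therefore the meromorphic
forms $\partial g_1$ and $\partial g_2$ are proportional on $W$, and so on $X$.
Their ratio is a meromorphic function, which is not constant because their
poles differ. On $W$ it is pulled back from the disc.

Resolve the indeterminacy of this function by a modification $X'\to X$ which is
an isomorphism over $W$, and let $X'\to C$ be the Stein factorization. A
general $L_s$ is a fiber of $X'\to C$. The positive-dimensional fibers of
$X'\to X$ are connected and miss $L_s$, so they map to points of $C$. Hence the
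map descends to $X$.
\end{proof}

\section{Potentials on infinite coverings}
\label{sect:pot}

\subsection{The Poincar\'e metric}

Let $\sigma_i$ be a section of $\OO(D_i)$ defining $D_i$, and choose Hermitian
metrics with $\norm{\sigma_i}<1/e$. For small $\epsilon>0$, the form
\[
\Omega=\omega-\epsilon\sum\nolimits_i dd^c\log\bigl(-\log\norm{\sigma_i}^2\bigr)
\]
is a complete K\"ahler metric of finite volume on $U$; compare \cite{CG}. We
have $\Omega\ge\omega/2$, so smooth forms on $X$ are bounded with respect to
$\Omega$. Moreover, $\Omega-\omega$ is the differential of a bounded form. All
norms on $U$ and its coverings will be taken with respect to $\Omega$.

We use Stokes' theorem in Gaffney's form \cite{Ga}: on a complete manifold, if
a locally Lipschitz form of codegree one and its differential are both
integrable, then the differential has integral zero. For example,
\begin{equation}
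\label{eq:same}
\int_U\alpha^2\wedge\Omega^{n-2}=\int_X\alpha^2\wedge\omega^{n-2}
\end{equation}
for each smooth, closed $(1,1)$-form $\alpha$ on $X$.

Put $dV=\Omega^n/n!$. For a real $(1,1)$-form $\beta$, let $\tr\beta$ be the
sum of its eigenvalues and $\abs{\beta}^2$ the sum of their squares. Then
\begin{equation}
\label{eq:hr}
\beta^2\wedge\Omega^{n-2}=(n-2)!\,\bigl((\tr\beta)^2-\abs{\beta}^2\bigr)\,dV.
\end{equation}
For a real function $a$, set $\Delta a=-\tr(dd^ca)$ and
$\abs{\nabla a}^2=\tr(da\wedge d^ca)$. Up to a constant factor, these are the
usual Laplacian and energy density.

\subsection{The covering}
\label{subsec:cover}

Let $B$ and $N$ be as in Theorem \ref{thm:lef}, and assume that the image $H$
of $\pi_1(N\setminus D)$ has infinite index in $G$.

The off-diagonal entries $Q_{ij}$ are non-negative, and they are positive when
$D_i$ meets $D_j$. As $B$ is connected, the Perron--Frobenius theorem gives an
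eigenvector $(n_i)$ for the largest eigenvalue of $Q$, with all $n_i>0$. That
eigenvalue is non-negative by hypothesis. So the real divisor
$F=\sum_{D_i\subseteq B}n_iD_i$ satisfies
\[
q:=F^2\cdot[\omega]^{n-2}\ge0.
\]
Choose $\kappa\in C^\infty_c(N)$ equal to $1$ near $B$, and set
\[
\varphi=-\kappa\sum_{D_i\subseteq B} n_i\log\norm{\sigma_i}^2,
\qquad \alpha=dd^c\varphi+[F].
\]
By the Poincar\'e--Lelong formula, $\alpha$ is a smooth, closed form on $X$,
with compact support in $N$, representing the class of $F$.

Let $\pi\colon\hU\to U$ be the connected covering defined by $H$. It is
complete and has infinite volume. One connected component $\hN$ of
$\pi^{-1}(N\setminus D)$ maps bijectively onto $N\setminus D$. We transfer
$\varphi$ and $\alpha$ to $\hN$, and extend them by zero to the rest of $\hU$.

\begin{prop}
\label{prop:pot}
There is a smooth real function $v$ on $\hU$ with the following properties.
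\begin{enumerate}
\item \label{p1} $dd^cv=-\alpha$.
\item \label{p2} For each bounded interval $I$, the integral of
$\abs{\nabla v}^2$ over $v^{-1}(I)$ is finite.
\item \label{p3} Let $N'$ be a component of $\pi^{-1}(N\setminus D)$ of finite
degree over $N\setminus D$. Then the sum of $v$ over the sheets of $N'$ extends
to a smooth function on $N$.
\item \label{p4} Let $\Xi$ be a smooth, closed, bounded, real $(n-1,n-1)$-form
on $\hU$, such that $\alpha\wedge\Xi=0$ and $dv\wedge d^cv\wedge\Xi\ge0$. Then
$dv\wedge d^cv\wedge\Xi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We obtain $v$ as a limit of resolvents, and check its properties in four steps.

\subsubsection*{Step 1}
The function $\mu=\tr\alpha$ is bounded and is supported on a set of finite
volume, so it belongs to $L^1\cap L^2$. Since $\hU$ is complete, $\Delta$ is
essentially self-adjoint on $C^\infty_c(\hU)$, and $L^2$ harmonic functions are
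constant; see \cite{St}. Since the volume is infinite, $\ker\Delta=0$. For
$\lambda>0$, put
\[
v_\lambda=(\Delta+\lambda)^{-1}\mu .
\]
This is a smooth function in $W^{1,2}(\hU)$. By the spectral theorem,
$\lambda v_\lambda\to0$ in $L^2$ as $\lambda\to0$.

Let $a\in C^\infty_c(\hU)$ be real. Stokes' theorem and \eqref{eq:same} give
\[
\int(dd^ca)^2\wedge\Omega^{n-2}=0,\qquad
\int(\alpha+dd^ca)^2\wedge\Omega^{n-2}=q.
\]
In view of \eqref{eq:hr}, this means that
\[
\norm{dd^ca}_2=\norm{\Delta a}_2,\qquad
\norm{\alpha+dd^ca}_2^2=\norm{\mu-\Delta a}_2^2-\frac{q}{(n-2)!}.
\]
By density, both identities hold on the whole domain of $\Delta$. Take
$a=v_\lambda$, so that $\mu-\Delta a=\lambda v_\lambda$. As $q\ge0$, we
conclude that $q=0$, and that
\begin{equation}
\label{eq:approx}
\alpha+dd^cv_\lambda\longrightarrow0\quad\text{in $L^2(\hU)$}.
\end{equation}

\subsubsection*{Step 2}
The $v_\lambda$ need not stay bounded. We control them by truncation, as
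Boccardo and Gallou\"et do for equations with $L^1$ data \cite{BG}. Let $I$ be
a bounded interval, and let $\tau$ be the primitive of its indicator function
with $\tau(0)=0$. Pair the equation $(\Delta+\lambda)v_\lambda=\mu$ with
$\tau(v_\lambda)\in W^{1,2}$. Since $v_\lambda\tau(v_\lambda)\ge0$, we get
\begin{equation}
\label{eq:slab}
\int_{\{v_\lambda\in I\}}\abs{\nabla v_\lambda}^2dV
\le\int\mu\,\tau(v_\lambda)\,dV\le\abs{I}\norm{\mu}_1 .
\end{equation}

Fix a small ball in $\hU$, and let $c_\lambda$ be a median of $v_\lambda$ on
it. Let $O$ be a connected, relatively compact, smooth domain containing this
ball. The truncation of $v_\lambda-c_\lambda$ at the levels $\pm k$ has median
zero on the ball, and has energy at most $2k\norm{\mu}_1$. By the
Sobolev--Poincar\'e inequality, its norm in $L^r(O)$ is at most $C_O\sqrt k$,
where $r=2n/(n-1)$. Hence
\[
\vol\bigl(O\cap\{\abs{v_\lambda-c_\lambda}\ge k\}\bigr)\le C_O^r\,k^{-r/2}.
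\]
As $r>2$, the functions $v_\lambda-c_\lambda$ are bounded in $L^1(O)$. Their
Laplacians $\mu-\lambda v_\lambda$ are bounded in $L^2$. By interior elliptic
estimates, they are bounded in $W^{2,2}_{\mathrm{loc}}(\hU)$.

Along some sequence $\lambda\to0$, then, $v_\lambda-c_\lambda$ converges to a
function $v$ in $W^{1,2}_{\mathrm{loc}}$, and almost everywhere together with
its gradient. We may assume that $c_\lambda\to+\infty$, or
$c_\lambda\to-\infty$, or $c_\lambda$ converges. In the last case we add a
constant to $v$ and reset $c_\lambda=0$.

Property \eqref{p1} follows from \eqref{eq:approx}, and implies that $v$ is
smooth. Property \eqref{p2} follows from \eqref{eq:slab} and Fatou's lemma.

\subsubsection*{Step 3}
We prove \eqref{p3}. Take a polydisc in $N$ around a smooth point of $D$, with
coordinates $(z,y)\in\C\times\C^{n-1}$ in which $D=\{z=0\}$. Let $\zeta(z)$ be
a radial cut-off function equal to $1$ near $0$, and let $\nu$ be a compactly
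supported form of top degree in the variables $y$. For $k\ge0$, set
$\chi=\zeta z^k\nu$. Then $dd^c\chi=dd^c(\zeta z^k)\wedge\nu$ has compact
support in $U$, and has integral zero.

The lift of $\chi$ to $N'$ is bounded, together with $d\chi$ and $d^c\chi$, and
$N'$ has finite volume. Since $v_\lambda$, $dv_\lambda$ and $dd^cv_\lambda$ are
in $L^2$, Stokes' theorem gives
\[
\int_{N'}dd^cv_\lambda\wedge\chi=\int_{N'}(v_\lambda-c_\lambda)\,dd^c\chi .
\]
In the limit, $-\int_{N'}\alpha\wedge\chi=\int_{N'}v\,dd^c\chi$.

Let $s$ be the sum of $v$ over the sheets of $N'$. If $N'=\hN$, let $a$ be a
smooth $dd^c$-potential of $\alpha$ on the polydisc; otherwise let $a=0$. Then
$s+a$ is pluriharmonic off $\{z=0\}$, and $\int(s+a)\,dd^c\chi=0$. Since $\nu$
is arbitrary, for every $y$ and every $k\ge 0$ we have
\[
\int(s+a)(z,y)\,dd^c(\zeta z^k)=0.
\]
Expand $(s+a)(z,y)$ as $b\log\abs{z}^2+\re\sum_{j\in\Z}a_jz^j$. By Green's
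formula, the last integral is a non-zero multiple of $b$ when $k=0$, and of
$a_{-k}$ when $k>0$. So $s+a$ extends harmonically across $z=0$ for each $y$.
By the Poisson formula, the extension is smooth in $(z,y)$, and so it is
pluriharmonic.

Thus $s$ extends across the smooth points of $D$. The singular locus of $D$ has
codimension at least two, and pluriharmonic functions extend across it by
Hartogs' theorem. This proves \eqref{p3}.

\subsubsection*{Step 4}
We first show that $v$ is bounded on at least one side. By \eqref{p3} for
$\hN$, there is a constant $m$ with $\abs{v}\le m$ on the support of $\alpha$.
Suppose $c_\lambda\ge0$, and apply \eqref{eq:slab} with
$I=[c_\lambda+m+1,\,c_\lambda+k]$, where $k>m+1$. On the support of $\mu$, the
functions $\tau(v_\lambda)$ are uniformly bounded and tend to zero almost
everywhere. Therefore $\nabla v=0$ on $\{m+1<v<k\}$. As $\hU$ is connected and
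$k$ is arbitrary, $v\le m+1$ everywhere. In the same way, if $c_\lambda\le0$,
then $v\ge-m-1$.

We now prove \eqref{p4}. Suppose first that $c_\lambda=0$. Then $v$ is bounded,
so $dv\in L^2$ by \eqref{p2}. Let $\xi_\lambda$ be the truncation of
$v_\lambda$ at the levels $\pm(m+2)$. By \eqref{eq:slab}, $d\xi_\lambda\to dv$
weakly in $L^2$. Apply Stokes' theorem to $\xi_\lambda\,d^cv\wedge\Xi$. As
$\alpha\wedge\Xi=0$, we get $\int d\xi_\lambda\wedge d^cv\wedge\Xi=0$. Hence
$\int dv\wedge d^cv\wedge\Xi=0$, as required.

Suppose next that $\abs{c_\lambda}\to\infty$, and set
\[
\xi_\lambda=\min\bigl(1,\max(0,2v_\lambda/c_\lambda)\bigr).
\]
These functions belong to $W^{1,2}$ and tend to $1$ almost everywhere. By
\eqref{eq:slab}, their energy is at most $2\norm{\mu}_1/\abs{c_\lambda}$, which
tends to zero.

Let $J\subseteq v(\hU)$ be a compact interval. Since $v$ is bounded on one
side, there is $\psi\in C^\infty_c(\R)$ with $\psi'\ge0$ on $v(\hU)$ and
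$\psi'>0$ on $J$. By \eqref{p2}, the form $\psi(v)\,d^cv$ is in $L^2$, and
$\psi'(v)\,dv\wedge d^cv$ is in $L^1$. Stokes' theorem gives
\[
\int\xi_\lambda\,\psi'(v)\,dv\wedge d^cv\wedge\Xi
=-\int d\xi_\lambda\wedge\psi(v)\,d^cv\wedge\Xi .
\]
The right side tends to zero. So $dv\wedge d^cv\wedge\Xi$ vanishes on
$v^{-1}(J)$, and $J$ was arbitrary.
\end{proof}

\section{The weak Lefschetz theorem}
\label{sect:lef}

In this section we prove Theorem \ref{thm:lef}. We keep the notation of
\S\ref{subsec:cover}, including the assumption that $H$ has infinite index. The
idea is to compare the function $v$ on $\hN$ with the same function on another
component over $N$. They turn out to define the same foliation, and a leaf of
finite volume is then found in the manner of \cite{Gr, ABR}.

The function $v+\varphi$ is pluriharmonic on $\hU$. By Proposition
\ref{prop:pot}\eqref{p3}, its restriction to $\hN$ extends to a pluriharmonic
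function $w$ on $N\setminus B$. Since all $n_i$ are positive, $w$ tends to
$+\infty$ along $B$. Take a compact neighborhood of $B$ in $N$, let $c_0$ be
the maximum of $w$ on its boundary, and let $V$ be the part of it where
$w>c_0$, including $B$. Then $V$ is open, and
\[
w\colon V\setminus B\longrightarrow(c_0,\infty)
\]
is proper.

Since $\pi$ has infinite degree, $\pi^{-1}(N\setminus D)$ has a component
$N'\ne\hN$. On $N'$ the function $v$ equals $v+\varphi$, so it is
pluriharmonic. It is not constant there, because $v+\varphi$ is real analytic
on $\hU$ and unbounded on $\hN$. We also write $w$ for the function
$w\circ\pi$ on $N'$.

\subsubsection*{Step 1}
We claim that $\partial v\wedge\partial w=0$ on $N'$. Let $\eta\ge0$ be a
smooth function with compact support in $(c_0,\infty)$, positive at some value
taken by $w$ on $V\setminus D$. The form $T=\eta(w)\,dw\wedge d^cw$ on
$V\setminus B$ is closed and has compact support. So it extends by zero to a
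smooth form on $X$.

Let $\Xi$ be equal to $\pi^*(T\wedge\Omega^{n-2})$ on $N'$, and to zero
elsewhere. This form is smooth, closed and bounded, and $\alpha\wedge\Xi=0$.
Over $V$, the form $dv\wedge d^cv\wedge\Xi$ on $N'$ is a positive multiple of
$\eta(w)\abs{\partial v\wedge\partial w}^2dV$, and it is zero elsewhere. By
Proposition \ref{prop:pot}\eqref{p4}, the holomorphic form
$\partial v\wedge\partial w$ vanishes on a non-empty open subset of $N'$. The
claim follows.

On the connected open set $N'_0\subseteq N'$ where $\partial w\ne0$, we can
thus write
\[
\partial v=h\,\partial w,
\]
with $h$ holomorphic. Both forms are closed, so $dh\wedge\partial w=0$. Hence
$v$, $w$ and $h$ are constant on the leaves of the foliation of $N'_0$ defined
by $\partial w$.

\subsubsection*{Step 2}
We claim that $h$ is not a real constant. Otherwise $v=hw+\text{const}$ on
$N'$, with $h\ne0$. If $N'$ has finite degree, then the sum of $v$ over its
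sheets is unbounded near $B$, contrary to Proposition
\ref{prop:pot}\eqref{p3}. Suppose $N'$ has infinite degree. For large $c$, the
function $w$ has positive energy on $\{c<w<c+1\}\cap(V\setminus D)$. So $v$ has
infinite energy on the preimage of this set in $N'$, contrary to Proposition
\ref{prop:pot}\eqref{p2}.

Therefore the open set
\[
O=\{x\in N'_0\mid \pi(x)\in V,\ \im h(x)\ne0\}
\]
is non-empty. It is a union of leaves.

\subsubsection*{Step 3}
We now find a compact leaf. On $O$ we have
\[
dv\wedge dw=2\im(h)\;i\,\partial w\wedge\bar\partial w,\qquad
dv\wedge d^cv=\frac{\abs{h}^2}{2\pi}\;i\,\partial w\wedge\bar\partial w .
\]
So $\Phi=(v,w)\colon O\to\R^2$ is a submersion, the components of its fibers
are leaves, and $\abs{dv\wedge dw}\le(4\pi/\abs{h})\,dv\wedge d^cv$. By
Fubini's theorem and Proposition \ref{prop:pot}\eqref{p2},
\[
\int_{[-k,k]\times\R}\vol\bigl(\Phi^{-1}(t)\cap\{\abs{h}>1/k\}\bigr)\,dt<\infty
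\]
for every $k\ge1$. Recall that $h$ is a non-zero constant on each leaf in $O$.
Hence, for almost every $t$, every leaf in $\Phi^{-1}(t)$ has finite volume for
$\Omega$, and so also for $\omega$.

The set $\Phi(O)$ is open. By Sard's theorem, we can choose such a point
$t=(t_1,c)\in\Phi(O)$ for which $c$ is a regular value of $w$ on
$V\setminus B$. The compact real hypersurface $\{w=c\}\cap V$ is then foliated,
without singularities, by the complex hypersurfaces tangent to
$\ker\partial w$. A leaf in $\Phi^{-1}(t)$ is a covering of $L\setminus D$, for
some leaf $L$ of this foliation. So $L$ has finite volume. A non-compact leaf
in a compact foliated manifold has infinite volume. Thus $L$ is a compact,
smooth complex hypersurface in $V\setminus B$.

\subsubsection*{Step 4}
The closed holomorphic form $\partial w$ has no zeros near $L$, and its
pull-back to $L$ vanishes. So it has a holomorphic primitive on a tubular
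neighborhood of $L$, equal to zero on $L$. On a smaller neighborhood
$W\subseteq V\setminus B$, this primitive is a proper submersion onto a disc,
with connected fibers. By Lemma \ref{lem:extend}, there is a pencil
$f\colon X\to C$ having a fiber disjoint from $B$. Then $f(B)$ is a connected,
proper analytic subset of $C$, that is, a point $b$.

It remains to see that $B$ is the whole fiber, which is Zariski's lemma. Write
$f^*b=\sum m_jY_j$. This divisor has intersection number zero with each $Y_j$,
and therefore
\[
\Bigl(\sum x_jm_jY_j\Bigr)^2\cdot[\omega]^{n-2}
=-\sum_{j<k}(x_j-x_k)^2\,m_jm_k\;Y_j\cdot Y_k\cdot[\omega]^{n-2}.
\]
The fiber is connected, so the right side is negative unless all $x_j$ are
equal. Since $q\ge0$, the divisor $F$ is a multiple of $f^*b$. This completes
the proof of Theorem \ref{thm:lef}. \qed

\section{Translation lengths and intersection numbers}
\label{sect:length}

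To apply Theorem \ref{thm:lef}, we need to bound the group of a neighborhood of
$B$, and to check that $B$ is not negative definite. Both are done using the
commutation relations among meridians.

\subsection{Commuting meridians}
\label{subsec:comm}

Fix a Riemannian metric on $X$. Choose $\epsilon>0$ so small that each ball of
radius $\epsilon$ lies in a coordinate polydisc which meets every $D_i$ in a
coordinate hyperplane, or not at all. Let $N_i$ be the open
$\epsilon$-neighborhood of $D_i$. We view $G$ as the deck group of the
universal cover $\widetilde U$.

Let $\tz\in\widetilde U$ lie over a point $z\in N_i\setminus D$. Inside the
ball of radius $\epsilon$ about $z$, and avoiding $D$, travel from $z$ towards
$D_i$, go once around it, and return. This loop defines an element
$\gamma_i(\tz)\in G$. The complement of $D$ in the polydisc has abelian
fundamental group. So $\gamma_i(\tz)$ is independent of the choices, and
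commutes with $\gamma_j(\tz)$ whenever the latter is defined. The function
$\gamma_i$ is locally constant, it satisfies
$\gamma_i(g\tz)=g\gamma_i(\tz)g^{-1}$, and its values are the meridians of
$D_i$. In particular, the stabilizer of a component of the preimage of
$N_i\setminus D$ centralizes the value of $\gamma_i$ on that component, and
contains it.

For a connected union $B$ of components of $D$, put
$N=\bigcup_{D_i\subseteq B}N_i$. Let $\tN$ be a component of the preimage of
$N\setminus D$ in $\widetilde U$. Its stabilizer $H$ is, up to conjugacy, the
image of $\pi_1(N\setminus D)$. The next lemma puts in abstract form an
argument from \cite{CS, LPT}.

\begin{lemma}
\label{lem:anchor}
Let $\LL\subseteq G$ be invariant under conjugation, and let $a$ be an
equivariant map from $\LL$ to a $G$-set, taking equal values on commuting
elements. Suppose the meridians of all components of $B$ lie in $\LL$. Then
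$a(\gamma_i(\tz))$ is the same for all $D_i\subseteq B$ and all $\tz\in\tN$
lying over $N_i$. This common value is fixed by $H$.
\end{lemma}

\begin{proof}
The functions $a\circ\gamma_i$ are locally constant, and agree where two of
them are defined. They combine to a locally constant, $H$-equivariant function
on the connected space $\tN$.
\end{proof}

\subsection{The divisor of translation lengths}

For an isometry $g$ of a metric space, let
$\ell(g)=\lim_{k\to\infty}d(x,g^kx)/k$ be its translation length. Suppose the
space is complete and $\CAT(0)$, and $g$ is semisimple with $\ell(g)>0$. The
union of the axes of $g$ splits as a product $Y'\times\R$. Each isometry
commuting with $g$ preserves this splitting, and acts on $\R$ by a translation;
see \cite[Theorem II.6.8]{BH}. We obtain a real-valued homomorphism $b$ on the
centralizer of $g$, with
\begin{equation}
\label{eq:b}
b(g)=\ell(g)\quad\text{and}\quad\abs{b(g')}\le\ell(g')\ \text{ for all $g'$}.
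\end{equation}

Computations like the following one are familiar from the study of
non-positively curved graph manifolds \cite{Le, KL}.

\begin{lemma}
\label{lem:length}
Let $H$ act by semisimple isometries on a complete $\CAT(0)$ space. Assume that:
\begin{enumerate}
\item $\ell(\gamma_i(\tz))>0$ for some $D_i\subseteq B$ and some $\tz\in\tN$;
\item $\ell(\gamma)=0$ whenever $\gamma\in H$ is a meridian of a component of
$D$ which meets $B$, but is not contained in it.
\end{enumerate}
Then $B$ is not negative definite.
\end{lemma}

\begin{proof}
For $D_i\subseteq B$, the elements $\gamma_i(\tz)$ with $\tz\in\tN$ are
conjugate in $H$, because $N_i\setminus D$ is connected. Let $\ell_i$ be their
translation length.

Suppose $\ell_i>0$. The image of $\pi_1(N_i\setminus D)$ in $H$ centralizes one
of these meridians. So \eqref{eq:b} gives a class
$b\in H^1(N_i\setminus D,\R)$. Let $Y$ range over the irreducible components of
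$D\cap N_i$, and let $\gamma_Y$ be a small loop around $Y$. The exact sequence
of the pair $(N_i,N_i\setminus D)$ shows that
\[
\sum\nolimits_Yb(\gamma_Y)\,[Y]=0\quad\text{in $H^2(N_i,\R)$}.
\]
Restrict this relation to $D_i$, multiply by $[\omega]^{n-2}$, and integrate.
Only those $Y$ which meet $D_i$ contribute, and we find
\[
\ell_iQ_{ii}+\sum_{Y\ne D_i}b(\gamma_Y)\int_{Y\cap D_i}\omega^{n-2}=0 .
\]
Let such a $Y$ be contained in $D_j$. By \eqref{eq:b} and the hypotheses,
$b(\gamma_Y)\le\ell_j$ if $D_j\subseteq B$, and $b(\gamma_Y)=0$ otherwise. It
follows that $\sum_{D_j\subseteq B}Q_{ij}\ell_j\ge0$.

Multiplying by $\ell_i$ and summing over $i$, we get
$\sum_{i,j}Q_{ij}\ell_i\ell_j\ge0$. Since the vector $(\ell_i)$ is non-zero,
$B$ is not negative definite.
\end{proof}

\section{Hyperbolic groups and their actions}
\label{sect:proofs}

\subsection{Almost malnormal subgroups}

A subgroup $P\subseteq\Gamma$ is \emph{almost malnormal} if $P\cap xPx^{-1}$ is
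finite for every $x\notin P$. If $P$ is also infinite and proper, then it has
infinite index.

\begin{prop}
\label{prop:mal}
Let $\rho\colon G\to\Gamma$ be an epimorphism, and let $P$ be a proper, almost
malnormal subgroup of $\Gamma$. Suppose $\rho$ sends a meridian $\gamma$ of
$D_k$ to an element of infinite order of $P$. Consider the union of the
components of $D$ whose meridians have images of infinite order, and let $B$ be
its connected component containing $D_k$. Then at least one of the following
holds.
\begin{enumerate}
\item \label{mal1} There is an open pencil $f$ such that $\rho(K_f)$ is finite.
\item \label{mal2} $B$ is negative definite.
\end{enumerate}
If $P$ acts by semisimple isometries on a complete $\CAT(0)$ space, with
$\ell(\rho(\gamma))>0$, then \eqref{mal1} holds.
\end{prop}

\begin{proof}
Let $\LL$ be the set of $g\in G$ for which $\rho(g)$ has infinite order and
lies in some conjugate $xPx^{-1}$. By almost malnormality, the coset $a(g)=xP$
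is determined by $g$, and the centralizer of $\rho(g)$ lies in $xPx^{-1}$. Two
components of $D$ which meet have commuting meridians, so all meridians of $B$
lie in $\LL$. Moreover, $a$ takes equal values on commuting elements of $\LL$.

Choose $\tN$ so that $\gamma=\gamma_k(\tz)$ for some $\tz\in\tN$. By Lemma
\ref{lem:anchor}, $\rho(H)\subseteq P$. Hence $H$ has infinite index in $G$.

Assume $B$ is not negative definite. By Theorem \ref{thm:lef}, it is a fiber of
a pencil $f$, which is then open. By Lemma \ref{lem:pencil}, $\rho(K_f)$ is a
normal subgroup of $\Gamma$ contained in $P$. It lies in every conjugate of
$P$, and so it is finite.

For the last assertion, let $H$ act through $P$. A component of $D$ which meets
$B$ without lying in it has meridians whose images are of finite order. So
Lemma \ref{lem:length} applies, and rules out \eqref{mal2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cusp}}

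In a relatively hyperbolic group, the peripheral subgroups are almost malnormal
\cite{Os1}. An element of infinite order which is not parabolic lies in a
virtually cyclic, almost malnormal subgroup \cite{Os2}. We apply Proposition
\ref{prop:mal} to the identity map of $G$. Alternative \eqref{mal1} cannot
occur, since by Lemma \ref{lem:pencil} it would give $G\in\FF$.

Let $\gamma$ be a meridian of $B$. If $\gamma$ is not parabolic, take for $P$
the virtually cyclic subgroup just mentioned. It is proper, because
$G\notin\FF$. It acts properly by isometries on $\R$, and $\gamma$ acts by a
non-trivial translation. This forces alternative \eqref{mal1}, a contradiction.

So $\gamma$ lies in a conjugate $P$ of a peripheral subgroup, and $B$ is
negative definite. Finally, suppose $P$ is a $\CAT(0)$ group. A proper
cocompact action is semisimple, and elements of infinite order have positive
translation length \cite[Proposition II.6.10]{BH}. This again forces
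alternative \eqref{mal1}. \qed

\subsection{Proof of Theorem \ref{thm:hyp}}

A word hyperbolic group is hyperbolic relative to the empty collection. Suppose
$G=\pi_1(X\setminus D)$ is as in the theorem, and $G\notin\FF$. By Theorem
\ref{thm:cusp}, all meridians have finite order. Lemma \ref{lem:finite} now
gives the direct implications in all three parts. The converse implications
follow from Lemma \ref{lem:F}. \qed

\subsection{Proof of Theorem \ref{thm:mono}}

\eqref{mono1} We may replace $\Gamma$ by $\rho(G)$. A loxodromic element for an
acylindrical action lies in a virtually cyclic, almost malnormal subgroup $P$;
see \cite[Lemma 6.5 and Corollary 6.6]{DGO}. Here $P\ne\Gamma$, and $P$ acts
properly on $\R$. So Proposition \ref{prop:mal} applies.

\eqref{mono2} Let $\LL$ be the set of elements of $G$ with positive translation
length. In a complete $\CAT(-1)$ space, each $g\in\LL$ preserves a unique
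geodesic line $a(g)$, its axis. Commuting elements of $\LL$ have the same axis.

Let $\gamma\in\LL$ be a meridian of $D_k$, with axis $A$. Consider the union of
the components of $D$ with meridians in $\LL$, and let $B$ be its connected
component containing $D_k$. By Lemma \ref{lem:anchor}, for a suitable $\tN$ the
group $H$ preserves $A$. Lemma \ref{lem:length}, applied to the action of $H$
on $A\cong\R$, shows that $B$ is not negative definite.

If $H$ had finite index, then every conjugate of $\gamma$ would have a positive
power preserving $A$. Its axis would then be $A$, and $G$ would preserve $A$,
contrary to our assumption. So Theorem \ref{thm:lef} and Lemma \ref{lem:pencil}
give an open pencil $f$ with $K_f\subseteq H$.

Being normal, $K_f$ preserves every translate of $A$. These translates are not
all equal, so $K_f$ contains no element of $\LL$. Thus $K_f$ acts on $A$
without translations, and fixes a point $x\in A$. By normality it also fixes
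$\gamma x$, and hence all of $A$. It follows that $K_f$ acts trivially on the
closed convex hull of the translates of $A$. \qed

\subsection{Proof of Corollary \ref{cor:picard}}

The manifold $M$ is aspherical, and $\Gamma=\pi_1(M)$ is torsion-free. The
action of $\Gamma$ on the universal cover of $M$ is acylindrical, and all
non-trivial elements are loxodromic. Let $\rho\colon G\to\Gamma$ be induced by
the given map.

If $\rho$ kills all meridians, it factors through $\pi_1(X)$. If $\rho(G)$ is
virtually cyclic, it is cyclic, and so $\rho$ factors through a free group. In
the remaining case, Theorem \ref{thm:mono}\eqref{mono1} gives an open pencil
with $\rho(K_f)=1$. Then $\rho$ factors through a free product of cyclic
groups, and kills its finite factors. So again it factors through a free group
of finite rank. Since $M$ and graphs are aspherical, these factorizations are
realized by maps, up to homotopy. \qed

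\section{Applications and examples}
\label{sect:apps}

\subsection{Three-manifolds and lattices}

Theorem \ref{thm:hyp} converts restrictions on K\"ahler groups into
restrictions on quasi-K\"ahler groups. For quasi-projective groups, the next
result is due to Friedl and Suciu \cite{FS}. The proof below does not use the
theorems of Agol and Wise.

\begin{corollary}
Let $M$ be a closed, orientable, irreducible $3$-manifold with at least one
hyperbolic piece in its geometric decomposition. Then $\pi_1(M)$ is not
quasi-K\"ahler.
\end{corollary}

\begin{proof}
The group $\pi_1(M)$ is infinite, torsion-free, and not free, so it is not in
$\FF$. It is hyperbolic relative to the groups of its maximal graph
submanifolds, and of the tori lying between hyperbolic pieces \cite{Da, BW}.
These graph manifolds have non-empty boundary, so their groups are $\CAT(0)$
groups, by Leeb's theorem \cite{Le}. If $\pi_1(M)$ were quasi-K\"ahler, it
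would be K\"ahler by Theorem \ref{thm:hyp}, and hence finite by \cite{DS}.
\end{proof}

In the same way, a cocompact lattice in $\mathrm{SO}(m,1)$ with $m\ge3$ is not
quasi-K\"ahler, since by Carlson and Toledo \cite{CT} it is not K\"ahler.

\subsection{The role of the hypotheses}

Neither relative hyperbolicity nor the condition on the peripheral subgroups
can simply be dropped.

\begin{example}
Let $U$ be the quotient of the ball in $\C^2$ by a neat, non-uniform arithmetic
lattice $G$, and let $X$ be its toroidal compactification. The group $G$ is
hyperbolic relative to Heisenberg groups, and is not in $\FF$. The components
of $D$ are elliptic curves of negative self-intersection, and their meridians
have infinite order. So the cusps allowed by Theorem \ref{thm:cusp} do occur.
\end{example}

\begin{example}
The product $F_2\times F_2$ of two free groups is a quasi-projective $\CAT(0)$
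group which is not in $\FF$. It is not K\"ahler, as it has a subgroup
$F_3\times F_2$ of index two with odd first Betti number. So Theorem
\ref{thm:hyp} does not extend to all $\CAT(0)$ groups.
\end{example}

\begin{remark}
Still, a $\CAT(0)$ group $G=\pi_1(U)$ has no cusps. Let $B$ be a connected
component of the union of the $D_i$ whose meridians have infinite order. By
Lemma \ref{lem:length}, $B$ is not negative definite. Theorem \ref{thm:lef}
then leaves three possibilities: all meridians have finite order; or $X$ has an
open pencil; or the punctured neighborhoods of such a divisor $B$ carry
subgroups of finite index in $G$. The last case includes the previous example,
and we do not know how to classify the groups arising from it.
\end{remark}

\begin{thebibliography}{00}

\bibitem{ABCKT} J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick, D.~Toledo,
{\em Fundamental groups of compact K\"ahler manifolds},
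Math. Surveys Monogr., vol.~44, Amer. Math. Soc., Providence, RI, 1996.

\bibitem{ABR} D.~Arapura, P.~Bressler, M.~Ramachandran,
{\em On the fundamental group of a compact K\"ahler manifold},
Duke Math. J. \textbf{68} (1992), 477--488.

\bibitem{BW} H.~Bigdely, D.~Wise,
{\em Quasiconvexity and relatively hyperbolic groups that split},
Michigan Math. J. \textbf{62} (2013), 387--406.

\bibitem{BM} I.~Biswas, M.~Mj,
{\em Quasiprojective three-manifold groups and complexification of
three-manifolds}, Int. Math. Res. Not. \textbf{2015}, 10041--10068.

\bibitem{BG} L.~Boccardo, T.~Gallou\"et,
{\em Non-linear elliptic and parabolic equations involving measure data},
J. Funct. Anal. \textbf{87} (1989), 149--169.

\bibitem{BH} M.~Bridson, A.~Haefliger,
{\em Metric spaces of non-positive curvature},
Grundlehren Math. Wiss., vol.~319, Springer, Berlin, 1999.

\bibitem{CG} J.~Carlson, P.~Griffiths,
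{\em A defect relation for equidimensional holomorphic mappings between
algebraic varieties}, Ann. of Math. \textbf{95} (1972), 557--584.

\bibitem{CT} J.~Carlson, D.~Toledo,
{\em Harmonic mappings of K\"ahler manifolds to locally symmetric spaces},
Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{69} (1989), 173--201.

\bibitem{CS} K.~Corlette, C.~Simpson,
{\em On the classification of rank-two representations of quasiprojective
fundamental groups}, Compos. Math. \textbf{144} (2008), 1271--1331.

\bibitem{Da} F.~Dahmani,
{\em Combination of convergence groups},
Geom. Topol. \textbf{7} (2003), 933--963.

\bibitem{DGO} F.~Dahmani, V.~Guirardel, D.~Osin,
{\em Hyperbolically embedded subgroups and rotating families in groups acting
on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem{DG} T.~Delzant, M.~Gromov,
{\em Cuts in K\"ahler groups}, in: Infinite groups: geometric, combinatorial
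and dynamical aspects, pp.~31--55, Progr. Math., vol.~248, Birkh\"auser, 2005.

\bibitem{DPS} A.~Dimca, S.~Papadima, A.~Suciu,
{\em Quasi-K\"ahler groups, $3$-manifold groups, and formality},
Math. Z. \textbf{268} (2011), 169--186.

\bibitem{DS} A.~Dimca, A.~Suciu,
{\em Which $3$-manifold groups are K\"ahler groups?},
J. Eur. Math. Soc. \textbf{11} (2009), 521--528.

\bibitem{Di} P.~Dingoyan,
{\em A factorisation theorem for curve with vanishing self-intersection},
\texttt{arXiv:1405.3593}.

\bibitem{FS} S.~Friedl, A.~Suciu,
{\em K\"ahler groups, quasi-projective groups, and $3$-manifold groups},
J. London Math. Soc. \textbf{89} (2014), 151--168.

\bibitem{Ga} M.~Gaffney,
{\em A special Stokes's theorem for complete Riemannian manifolds},
Ann. of Math. \textbf{60} (1954), 140--145.

\bibitem{GM} M.~Goresky, R.~MacPherson,
{\em Stratified Morse theory}, Springer, Berlin, 1988.

\bibitem{Gr} M.~Gromov,
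{\em Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{308} (1989), 67--70.

\bibitem{KL} M.~Kapovich, B.~Leeb,
{\em Actions of discrete groups on nonpositively curved spaces},
Math. Ann. \textbf{306} (1996), 341--352.

\bibitem{Le} B.~Leeb,
{\em $3$-manifolds with(out) metrics of nonpositive curvature},
Invent. Math. \textbf{122} (1995), 277--289.

\bibitem{LPT} F.~Loray, J.~V.~Pereira, F.~Touzet,
{\em Representations of quasi-projective groups, flat connections and
transversely projective foliations},
J. \'Ec. polytech. Math. \textbf{3} (2016), 263--308.

\bibitem{NR} T.~Napier, M.~Ramachandran,
{\em The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology
of K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

\bibitem{No} M.~Nori,
{\em Zariski's conjecture and related problems},
Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 305--344.

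\bibitem{OA} OpenAI,
{\em A torsion-free hyperbolic group that is not residually finite},
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Os1} D.~Osin,
{\em Relatively hyperbolic groups: intrinsic geometry, algebraic properties,
and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no.~843.

\bibitem{Os2} D.~Osin,
{\em Elementary subgroups of relatively hyperbolic groups and bounded
generation}, Internat. J. Algebra Comput. \textbf{16} (2006), 99--118.

\bibitem{Pe} J.~V.~Pereira,
{\em Fibrations, divisors and transcendental leaves},
J. Algebraic Geom. \textbf{15} (2006), 87--110.

\bibitem{St} R.~Strichartz,
{\em Analysis of the Laplacian on the complete Riemannian manifold},
J. Funct. Anal. \textbf{52} (1983), 48--79.

\bibitem{To} B.~Totaro,
{\em The topology of smooth divisors and the arithmetic of abelian varieties},
Michigan Math. J. \textbf{48} (2000), 611--624.

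\end{thebibliography}
\end{document}
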